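\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newtheorem{qu}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\QA}{\mathfrak A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ex}{\mathbb E}

\begin{document}

\title{Every finite-dimensional nilpotent algebra is a compact-by-approximable algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be $c_0$ or $\ell^p$, where $1\le p<\infty$ and $p\ne2$. We show that every
finite-dimensional nilpotent algebra is isomorphic to $\QA_X=\K(X)/\A(X)$ for some closed
subspace $X\subset E$ that fails the compact approximation property. We deduce that
(i) there is $X\subset E$ without the approximation property on which every compact operator is
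approximable, which solves Problem 1.e.9 of Lindenstrauss and Tzafriri,
(ii) for each $r\ge0$ there is $X\subset E$ for which $\QA_X$ is non-zero and has exactly $r$
non-trivial closed ideals,
(iii) there is $Z\subset E$ for which $\QA_Z$ has the largest possible number of closed ideals,
namely $2^{\mathfrak c}$ for $E=\ell^1$ and $\mathfrak c$ otherwise.
\end{abstract}

\maketitle

\section{Introduction}

For a Banach space $X$ let $\K(X)$ denote the compact operators on $X$, and let $\A(X)$ be the
norm closure of the finite-rank operators. The compact-by-approximable algebra
$\QA_X=\K(X)/\A(X)$ is a radical Banach algebra, and it vanishes when $X$ has the approximation
property (A.P.). It is an old question whether, conversely, $\QA_X=\{0\}$ forces $X$ to have the
A.P.; see \cite{B}, \cite[Problem 1.e.9]{LT} and \cite[Problem 2.7]{C}.

Following questions of Dales, Tylli and Wirzenius studied the size of $\QA_X$ in \cite{TW21} and
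its closed ideals in \cite{TW22}. They obtained non-trivial closed ideals for certain direct sums,
and for certain subspaces of $c_0$ and of $\ell^p$ with $p>4$. They also found a continuum of
closed ideals for a special non-reflexive space. Their Question 4.9 asks whether
$\QA_X\ne\{0\}$ must contain a non-trivial closed ideal when $X\subset\ell^p$.
Later Wirzenius \cite{W} found $X\subset c_0$ for which $\QA_X$ contains two incomparable infinite
chains of closed ideals, and further families of ideals and subideals appear in \cite{TW23,TW25}.
These results exhibit ideals inside algebras that are otherwise unknown. To our knowledge $\QA_X$
has not been determined for any space $X$ failing the A.P.

In Section \ref{main} we determine $\QA_X$ for a family of subspaces of $c_0$ and of $\ell^p$, for
every $p\neq2$. Theorem \ref{realise} says that all finite-dimensional nilpotent algebras occur,
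including $\{0\}$. A finite-dimensional radical algebra is nilpotent (see \cite[Section 2]{TW22}),
so this identifies the finite-dimensional compact-by-approximable algebras. The proof rests on some
finite-dimensional seminorms, which are constructed in Section \ref{blocks}.
In Section \ref{final} we deduce negative answers to both questions above, and we obtain subspaces
with any prescribed finite number, or the maximal number, of non-trivial closed ideals.

Our spaces are chains of finite-dimensional levels. Consecutive levels are linked so that the
normalised traces of any operator on them converge, which is the method of Enflo \cite{E}, Davie
\cite{Da} and Szankowski \cite{Sz}. The new point is to make the limit trace the \emph{only}
obstruction to approximation. The links are chosen so that an operator can be cut off at any even
level where most of its rows are small. On a sparse set of levels we add a much stronger norm,
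which forces every operator to be close to a scalar on that level. Finite-dimensional spaces with
few operators go back to Gluskin \cite{G} and Szarek \cite{Sk}. We obtain them from systems of
distinguished subspaces, an algebraic device of Brenner \cite{Br} and Corner \cite{Co}. For $p<2$
we use sums of three-valued random variables, as in Rosenthal \cite{R}.

\medskip

\textit{Preliminaries.} The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$. The space $X$
has the compact approximation property (C.A.P.) if its identity is a limit of compact operators,
uniformly on compact sets. The A.P. implies the C.A.P.

An \emph{$L^t$-seminorm} has the form $z\mapsto\|Uz\|_{L^t}$ with $U$ linear. We use the following
standard facts, see \cite{AK}. The space $\ell^2$ embeds isometrically into every $L^t$, and $L^s$
embeds isometrically into $L^t$ for $1\le t\le s\le2$. For $1\le t\le2$ the space $L^t$ has type
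$t$ with constant $1$. Finite-dimensional subspaces of $L^p$ embed $2$-isomorphically into
$\ell^p$, and all finite-dimensional spaces embed $2$-isomorphically into $c_0$.

Throughout $E$ is $c_0$, or $\ell^p$ with $1\le p<\infty$ and $p\ne2$. For $E=c_0$ we put $p=4$.
If $p>2$, let $q=2$ and $p_n=p$. If $p<2$, fix $q\in(p,2)$ and define $p_n$ by
\[
1/p_n=1/q+1/\log n ,
\]
so that $p<p_n<q$ for large $n$. Logarithms are to base $2$, the dual exponent of $q$ is $q'$, and
$\theta_n=2^{-\sqrt n}$. The letter $C$ denotes varying constants that depend only on $p$, $q$ and
the matrix size $m$ below. Scalar $m\times m$ matrices carry the operator norm of $\ell^\infty_m$.
The trace $\tr$ is normalised so that $\tr I=1$.

\section{Spaces with a prescribed algebra $\QA_X$}\label{main}

Our main result is the following.

\begin{thm}\label{realise}
Let $\mathfrak N$ be a finite-dimensional nilpotent algebra over $\mathbb K$, possibly $\{0\}$.
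Then there is a closed subspace $X\subset E$ that fails the C.A.P. and satisfies
$\QA_X\cong\mathfrak N$.
\end{thm}

It will follow from a more explicit statement.

\begin{thm}\label{matrix}
Let $(W_k)$ be a sequence of invertible $m\times m$ matrices, where $m\geq1$, and put
\[
\mathfrak B=\{B\in M_m(\mathbb K): W_kBW_k^{-1}\to0\}.
\]
There is a Banach space $X$ of $m$-tuples which embeds isomorphically into $E$ and fails the C.A.P.,
such that $\mathfrak B$ acts faithfully on $X$ by matrix multiplication and
$\K(X)=\A(X)\oplus\mathfrak B$.
\end{thm}

Let $H_n=\mathbb K^{\{0,1\}^n}$, with unit vectors $e_\omega$, bilinear pairing
$\langle\cdot,\cdot\rangle$ and the usual norms $\|\cdot\|_t$. A vector $y\in H_{n+1}$ consists of
two halves $y^{(0)},y^{(1)}\in H_n$. For $j=(h,\eta)\in J=\{0,1\}\times\{\pm1\}$ put
$\pi_jy=\eta y^{(h)}$, and let $\iota_j:H_n\to H_{n+1}$ be the transpose of $\pi_j$. Thus
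$\pi_j\iota_j=I$. We consider sequences $x=(x_n)$ with $x_n\in H_n$, and call $x_n$ the $n$th
\emph{level} of $x$. The next proposition is proved in Section \ref{blocks}.

\begin{prop}\label{block}
There are $n_0$, and for $n\ge n_0$ seminorms $N_{n,j}$ ($j\in J$) and a norm $\rho_n$ on $H_n$,
with the following properties. Let $\mathcal R$ be any set of even integers. Put $r_n=\rho_n$ for
$n\in\mathcal R$ and $r_n=\|\cdot\|_q$ otherwise, and let
\[
\nu_n(x)=r_n(x_n)+\sum_{j\in J}N_{n,j}(x_n-\pi_jx_{n+1}).
\]

(a) One has $N_{n,j}\le n^{10}\|\cdot\|_q$, $N_{n,j}(e_\omega)\le1$ and
$\|\cdot\|_q\le\rho_n\le2^n\|\cdot\|_q$. Moreover, $\nu_n$ is $C$-equivalent to an
$L^{p_n}$-seminorm.

\smallskip

(b) For all $n$ and $j$ there are $\alpha>0$ and a finitely valued real random vector $u\in H_n$
such that
\[
\Ex\langle Su,u\rangle=\tr S,\qquad \alpha|\langle z,u\rangle|\le Cn^{-10}N_{n,j}(z)
\]
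for all operators $S$ on $H_n$ and all $z\in H_n$. The sequence $w$ with $w_n=u$,
$w_{n+1}=\iota_ju$ and all other levels zero satisfies $\nu_l(w)\le C\alpha$ for all $l$.

\smallskip

(c) For even $n$ there is a finite family $(f_i,\varphi_i,v_i)_{i\in\Lambda_n}$ as follows. The
family $(f_i)\subset H_n^*$ is a union of at most four orthonormal bases. The $\varphi_i$ are
linear functionals of $(x_n,x_{n+1})$, the $v_i$ belong to $H_{n+1}$, and
\[
\|(\varphi_i(x))_i\|_q\le4(\|x_n\|_q+\|x_{n+1}\|_q),\qquad
\Big\|\sum_ic_iv_i\Big\|_q\le4\|(c_i)\|_q .
\]
For $I\subset\Lambda_n$ let $\Phi^n_Ix$ agree with $x$ on the levels $\le n$, equal
$\sum_{i\in I}\varphi_i(x)v_i$ on level $n+1$, and vanish on the later levels. If
\[
|I|\le2^n\theta_n,\qquad \nu_n(x)+\nu_{n+1}(x)\le1,\qquad |f_i(x_n)|\le\theta_n\ \text{ for }i\notin I,
\]
then $\nu_n(\Phi_I^nx)+\nu_{n+1}(\Phi_I^nx)\le C$.

\smallskip

(d) Let $n$ be even. Suppose that $t=q$, or that $p<2$ and $t=p_l$ with $l\ge2^{\sqrt n}$. Then
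every contraction $S$ from a subspace of $L^t$ into $(H_n,\rho_n)$ satisfies
$\sum_i\|f_i\circ S\|\le2^{n-n^{2/3}}$.

\smallskip

(e) Let $n$ be even. Every contraction $S$ on $(H_n,\rho_n)$ with $\tr S=0$ satisfies
$\sum_i\|f_i\circ S\|_2\le2^{n-n^{2/3}}$.
\end{prop}

We now define the space of Theorem \ref{matrix}. Choose multiples $n_1<n_2<\dots$ of $4$ such that
\[
n_{k+1}\ge2^{n_k},\qquad n_k/2\ge\max\{n_0,\|W_i\|,\|W_i^{-1}\|:i\le k+1\},
\]
and let $\mathcal R=\{n_k:k\ge1\}$. The $k$th \emph{stage} consists of the levels $l$ with
$n_k/2\le l<n_{k+1}/2$, and for these we put $W(l)=W_k$. Note that $W(l)=W(l+1)$ for even $l$.
For an $m$-tuple $x=(x^1,\dots,x^m)$ of sequences $x^a=(x^a_l)_{l\ge n_1/2}$ put
\[
\mu_l(x)=\max_a\nu_l\big((W(l)x)^a\big),\qquad \sigma_l=\mu_l+\mu_{l+1}.
\]
Let $X$ consist of those $x$ for which $(\mu_l(x))_l\in E$, with $\|x\|=\|(\mu_l(x))_l\|_E$.

The seminorm $\mu_l$ depends only on the levels $l$ and $l+1$, and it controls level $l$. Hence $X$
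is a closed subspace of the $E$-sum of the finite-dimensional spaces defined by the $\mu_l$. By (a)
it embeds into $E$. A bounded operator $T$ on $X$ is compact if and only if
\[
t_n(T):=\sup_{\|x\|\le1}\|(\mu_l(Tx))_{l\ge n}\|_E\to0 .
\]
Since $\mu_l(Bx)\le\|W(l)BW(l)^{-1}\|\,\mu_l(x)$, every $B\in\mathfrak B$ acts as a compact
operator on $X$.

For $T\in\mathcal L(X)$ let $T^{ab}_{ll'}:H_{l'}\to H_l$ be the block of $T$ from level $l'$ of
component $b$ to level $l$ of component $a$. Define the $m\times m$ matrix
$\beta_l(T)=(\tr T^{ab}_{ll})_{a,b}$.

\begin{lma}\label{trace}
The limit $\beta(T)=\lim_l\beta_l(T)$ exists. Each of its entries has the form
$T\mapsto\sum_ix_i^*(Tx_i)$ with $\sum_i\|x_i^*\|\|x_i\|<\infty$. For $n\in\{n_k,n_k+1\}$ one has
\begin{equation}\label{rate}
\|W_k(\beta_n(T)-\beta(T))W_k^{-1}\|\le Cn^{-9}t_{n_k}(T)+C2^{-n}\|T\|.
\end{equation}
Moreover, $\beta$ vanishes on $\A(X)$ and maps $\K(X)$ into $\mathfrak B$.
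\end{lma}

\begin{proof}
Fix $l,a,b$. For $j\in J$ take $\alpha,u,w$ from (b) at level $l$, and place $w$ in component $b$.
Put $w^*(x)=\langle x_l^a-\pi_jx^a_{l+1},u\rangle$. Then
\[
\Ex\, w^*(Tw)=\tr\big(T^{ab}_{ll}+T^{ab}_{l,l+1}\iota_j-\pi_jT^{ab}_{l+1,l}
-\pi_jT^{ab}_{l+1,l+1}\iota_j\big).
\]
When we average over $j$, the two middle terms cancel and we obtain the $(a,b)$ entry of
$\beta_l(T)-\beta_{l+1}(T)$. The matrices $W(l-1),W(l),W(l+1)$ and their inverses have norm at most
$l$. So (b) gives $\|w^*\|\|w\|\le Cl^{-8}$, which proves the first two claims.

If $n_k\le l\le n_{k+1}/2-2$, then these three matrices equal $W_k$. The same computation in the
coordinates $W_kx$ gives
\[
\|W_k(\beta_l(T)-\beta_{l+1}(T))W_k^{-1}\|\le Cl^{-10}t_{n_k}(T).
\]
The larger $l$ contribute at most $Cn_k^2n_{k+1}^{-7}\|T\|$ in total. This proves \eqref{rate}.

In the coordinates $W_kx$ the unit vectors on level $n_k+1$ have norm at most $C$, by (a). Hence
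$\|W_k\beta_{n_k+1}(T)W_k^{-1}\|\le Ct_{n_k}(T)$. Together with \eqref{rate} this shows that
$\beta(T)\in\mathfrak B$ for compact $T$.

Finally, let $T=x^*\otimes y$. The $(a,b)$ entry of $\beta_l(T)$ is $2^{-l}$ times the value of
$x^*$ at $y^a_l$, placed on level $l$ of component $b$. For odd $l$ this is at most
$C2^{-l}l^{12}\|x^*\|\|y\|$ in modulus, so $\beta(T)=0$.
\end{proof}

The following converse is the main step.

\begin{prop}\label{kernel}
If $T\in\K(X)$ and $\beta(T)=0$, then $T\in\A(X)$.
\end{prop}

\begin{proof}
Let $\|T\|\le1$ and $0<\varepsilon<1$. We will find a finite-rank operator within $C\varepsilon$ of
$T$. Take $k$ large, depending on $\varepsilon$ and $T$, and put
\[
n=n_k,\qquad M=2^{\lceil\sqrt n\,\rceil}.
\]
The levels from $n$ to $M+1$ lie in the $k$th stage. We may assume that $t_n(T)\le\varepsilon$.
If $E\ne\ell^1$, then a bounded sequence in $X$ whose supports move to infinity is weakly null. In
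this case we may also assume that $\|Tx\|\le\varepsilon\|x\|$ whenever $x$ vanishes on the levels
$\le n$. After replacing $x$ by $W_kx$ and $W_i$ by $W_iW_k^{-1}$, we have $W_k=I$ and
$\|W_i^{\pm1}\|\le n^2$ for $i\le k$.

\smallskip

\textit{Step 1: removing the trace on level $n$.} The matrix $\lambda=\beta_n(T)$ satisfies
$\|\lambda\|\le C\varepsilon n^{-9}$ by \eqref{rate}. Put $\kappa_l=\max(0,1-4|l-n|/n)$, and define
the finite-rank operator $G$ by $(Gx)_l=\kappa_l\lambda x_l$. Since
$|\kappa_l-\kappa_{l+1}|\le4/n$, part (a) gives
\[
\mu_l(Gx)\le\|\lambda\|\big(\mu_l(x)+Cn^9\mu_{l+1}(x)\big).
\]
Thus $\|G\|\le C\varepsilon$. We replace $T$ by $T-G$. Then $\|T\|\le C$, the two smallness
assumptions above hold with $C\varepsilon$ in place of $\varepsilon$, and $\beta_n(T)=0$.

Write $[y]=\|(\mu_l(y))_{l\le n+1}\|_E$. The maps $\Phi^l_I$ will act on each of the $m$
components, so they commute with scalar matrices.

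\smallskip

\textit{Step 2: cutting on the right.} We claim that for each even $L\ge M$ there is an operator
$\Psi_L=\Phi^L_I$ with the following property. For every $x\in X$ there is a vector $\tilde x_L$,
which agrees with $x$ on the levels $\le L$ and vanishes on the levels $>L+1$, such that
\begin{equation}\label{right}
\sigma_L(\tilde x_L)\le C\sigma_L(x),\qquad [T(\Psi_Lx-\tilde x_L)]\le\varepsilon\sigma_L(x).
\end{equation}
In particular $\|\tilde x_L\|\le C\|x\|$. The vector $\tilde x_L$ need not depend linearly on $x$.

In this step we use the coordinates $W(L)x$, and we put $\theta=\theta_L$. The seminorm $[\,\cdot\,]$
has rank $D\le m2^{n+3}\le\theta^{-1}$. An Auerbach basis gives $g_1,\dots,g_D\in X^*$ with
$\|g_r\|\le C$ and $[Tx]\le\sum_r|g_r(x)|$. For $i\in\Lambda_L$ let $v_i^b$ be $v_i$ placed on level
$L+1$ of component $b$. By (a) and (c),
\[
\sum_i|g_r(v_i^b)|^{q'}\le(CL^{10})^{q'} .
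\]
Hence the set $I=\{i:|g_r(v_i^b)|>\theta^4\text{ for some }r,b\}$ has at most $\theta^{-C}$
elements. Put $\Psi_L=\Phi^L_I$. Given $x$, let
\[
A=\{i:|f_i(x_L^a)|>\theta\sigma_L(x)\text{ for some }a\},\qquad \tilde x_L=\Phi^L_{I\cup A}x .
\]
Bessel's inequality and $q\le2$ give $|A|\le4m\theta^{-2}$. So $|I\cup A|\le2^L\theta$, and (c)
yields the first estimate in \eqref{right}. The second one follows from
\[
[T(\Psi_Lx-\tilde x_L)]\le\sum_{i\in A\setminus I}\sum_b|\varphi_i(x^b)|\,[Tv_i^b]
\le C|A|\,\sigma_L(x)D\theta^4\le C\theta\sigma_L(x).
\]

\smallskip

\textit{Step 3: cutting on the left.} Let $Y$ be the space of vectors supported on the levels
$\le M+1$, equipped with the $\ell^q$-norm of all the coordinates. Recall that $2^{n_{k-1}}\le n$
and that $n$ is the only element of $\mathcal R$ in $[n,M+1]$. By (a) we have
$\|y\|\le M^C\|y\|_q$ if $y\in Y$ vanishes on level $n$. If $y$ is supported on level $n$, then
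$\|y\|\le Cn^{10}\max_b\rho_n(y_n^b)$. Also $\rho_n((Ty)^a_n)\le\|Ty\|$.

Apply (d) with $t=q$ to $y\mapsto(Ty)_n^a$ on the vectors of the first kind. Apply (e) to the blocks
$T^{ab}_{nn}$, which have trace zero by Step 1. Since $\|\cdot\|_{q'}\le\|\cdot\|_2$, we get
\[
\sum_{i\in\Lambda_n}\sum_a\big\|y\mapsto f_i((Ty)^a_n)\big\|_{Y^*}\le M^C2^{n-n^{2/3}} .
\]
We have $\|\Psi_Mx\|_q\le M^C\|x\|$ by (c), and $M\le2^{\sqrt n+1}$. Markov's inequality therefore
gives a set $I_0\subset\Lambda_n$ with $|I_0|\le2^n\theta_n$ such that
\[
|f_i((T\Psi_Mx)^a_n)|\le\varepsilon\theta_n\|x\|\qquad\text{for }i\notin I_0\text{ and all }a,x.
\]
Moreover, $\sigma_n(T\Psi_Mx)\le C\varepsilon\|x\|$ by \eqref{right} and
$t_n(T)\le C\varepsilon$. Put $F_0=\Phi^n_{I_0}T\Psi_M$. Part (c) yields
\begin{equation}\label{left}
\sigma_n(F_0x)\le C\varepsilon\|x\|.
\end{equation}
Note that $F_0x$ agrees with $T\Psi_Mx$ on the levels $\le n$ and vanishes on the levels $>n+1$.

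\smallskip

\textit{Step 4: the case $E\ne\ell^1$.} The vector $x-\tilde x_M$ vanishes on the levels $\le n$,
so $\|T(x-\tilde x_M)\|\le C\varepsilon\|x\|$. By \eqref{right} we get
$[Tx-T\Psi_Mx]\le C\varepsilon\|x\|$. This controls the terms $\mu_l(Tx-F_0x)$ with $l<n$. The terms
with $l\ge n$ are controlled by $t_n(T)$ and \eqref{left}. Hence $\|T-F_0\|\le C\varepsilon$.

\smallskip

\textit{Step 5: the case $E=\ell^1$.} Here $T$ need not be small on the distant levels, and we cut
it there piece by piece. For even $L\ge M$ put
\[
D_L=T(\Psi_{L+2}-\Psi_L),\qquad s_L=\sigma_L+\sigma_{L+2}.
\]
The vector $\tilde x_{L+2}-\tilde x_L$ is supported on the levels $L+1,L+2,L+3$, and its norm is at
most $Cs_L(x)$. So \eqref{right} gives
\[
[D_Lx]\le Cs_L(x),\qquad \sigma_n(D_Lx)\le C\varepsilon s_L(x).
\]
Since $(p_l)$ is increasing, $s_L$ is $C$-equivalent to an $L^{p_L}$-seminorm. We may thus apply (d)
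with $t=p_L$ to $x\mapsto(D_Lx)^a_n$. This gives $I_L\subset\Lambda_n$ with $|I_L|\le2^n\theta_n$
and $|f_i((D_Lx)^a_n)|\le\varepsilon\theta_ns_L(x)$ for $i\notin I_L$. By (c),
\[
\sigma_n(\Phi^n_{I_L}D_Lx)\le C\varepsilon s_L(x),\qquad \|\Phi^n_{I_L}D_Lx\|\le Cs_L(x).
\]
As $\sum_Ls_L(x)\le2\|x\|$, the formula $Fx=F_0x+\sum_L\Phi^n_{I_L}D_Lx$ defines a bounded operator.
Its range is supported on the levels $\le n+1$, so it has finite rank. Also
$\sigma_n(Fx)\le C\varepsilon\|x\|$.

By \eqref{right} we have $\tilde x_L\to x$ and $[Tx-T\Psi_Lx]\to0$ as $L\to\infty$. The sum
telescopes on the levels $\le n$, and so $\mu_l(Tx-Fx)=0$ for $l<n$. As in Step 4 we conclude that
$\|T-F\|\le C\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{matrix}]
Clearly $\beta(B)=B$ for $B\in\mathfrak B$. If $T\in\K(X)$, then $\beta(T)\in\mathfrak B$ by Lemma
\ref{trace}, and $T-\beta(T)\in\A(X)$ by Proposition \ref{kernel}. Since $\beta$ vanishes on
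$\A(X)$, we get $\K(X)=\A(X)\oplus\mathfrak B$.

By Lemma \ref{trace} the functional $T\mapsto\tr\beta(T)$ is continuous for uniform convergence on
compact sets \cite[Proposition 1.e.3]{LT}. It equals $1$ at the identity. It vanishes on $\K(X)$,
because $\tr B=\tr W_kBW_k^{-1}\to0$ for $B\in\mathfrak B$. Hence $X$ fails the C.A.P.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realise}]
Let $U$ be the unitisation of $\mathfrak N$. Then $\mathfrak N$ acts faithfully on $V=U\oplus U$ by
left multiplication. Consider the invariant subspaces $U\oplus0$, $0\oplus U$ and
$\{(u,ub):u\in U\}$, where $b$ runs through a basis of $U$ that contains $1$. An operator that
preserves all of them has the form $S\oplus S$, where $S$ commutes with right multiplications. It is
therefore left multiplication by an element of $U$. If the operator is nilpotent, this element
belongs to $\mathfrak N$.

Let $V_0$ be one of these subspaces. Refine the chain
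\[
V\supset\mathfrak NV+V_0\supset\mathfrak N^2V+V_0\supset\dots\supset V_0\supset\mathfrak NV_0
\supset\dots\supset\{0\}
\]
to a complete flag. In an adapted basis $\mathfrak N$ acts by strictly upper triangular matrices. Put
$\Delta_s=\operatorname{diag}(s,s^2,\dots,s^m)$ in this basis, where $m=\dim V$. Then
$\Delta_sB\Delta_s^{-1}\to0$ as $s\to\infty$ exactly when $B$ is strictly upper triangular, and such
a $B$ is nilpotent and preserves $V_0$.

Let $(W_k)$ interleave the finitely many sequences $(\Delta_s)_{s\in\mathbb N}$ so obtained. By the
first paragraph $\mathfrak B=\mathfrak N$, and Theorem \ref{matrix} applies.
\end{proof}

\section{The finite-dimensional seminorms}\label{blocks}

In this section we prove Proposition \ref{block}. All estimates are for sufficiently large $n$, and
this determines $n_0$. Put
\[
K=2^{n^{3/4}},\qquad d_r=2^{r\lfloor n/12\rfloor}\le2^{n/2}\quad(r=1,\dots,6).
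\]
We define four signed permutation matrices on $H_{n-1}$. Let $g_3=I$, let $g_4$ shift the $n-1$
binary digits of $\omega$ cyclically, let $g_5$ flip the first digit, and let $g_6$ be
multiplication by $(-1)^{\omega_1}$. Define $P_r:H_n\to H_{n-1}$ and $Q_r:H_{n-1}\to H_n$ by
\begin{align*}
P_1y&=y^{(0)},& P_2y&=y^{(1)},& P_ry&=y^{(0)}-g_ry^{(1)},\\
Q_1z&=(0,z),& Q_2z&=(z,0),& Q_rz&=(g_rz,z)\qquad(3\le r\le6).
\end{align*}
Thus $P_rQ_r=0$. We write $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm.

\begin{lma}\label{six}
If $S$ is an operator on $H_n$ with $\tr S=0$ and $\|P_rSQ_r\|_{HS}\le\delta$ for $r=1,\dots,6$,
then $\|S\|_{HS}\le Cn\delta$.
\end{lma}

\begin{proof}
Write $S=(S_{hh'})$ as a $2\times2$ operator matrix. The cases $r=1,2$ bound $S_{01}$ and $S_{10}$
by $\delta$. The other cases then give $\|S_{00}g_r-g_rS_{11}\|_{HS}\le3\delta$. Hence
$\|S_{00}-S_{11}\|_{HS}\le3\delta$ and $\|S_{00}g_r-g_rS_{00}\|_{HS}\le6\delta$.

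Let $g$ be the product of a translation of $\{0,1\}^{n-1}$ and multiplication by a Walsh function. Up
to sign, $g$ is a word of length at most $3n$ in $g_4,g_5,g_6$. So
$\|gS_{00}g^{-1}-S_{00}\|_{HS}\le18n\delta$. The average of $gS_{00}g^{-1}$ over all such $g$ is
$(\tr S_{00})I$. Thus $S$ is within $Cn\delta$ of a scalar, and the scalar nearest to $S$ is
$(\tr S)I=0$.
\end{proof}

Since $\sum_i\|f_i\circ S\|_2\le4\cdot2^{n/2}\|S\|_{HS}$, property (e) will follow once we find
$c>0$, independent of $n$, such that
\begin{equation}\label{HS}
\|P_rSQ_r\|_{HS}^2\le C2^nK^{-c}\qquad\text{for all $r$ and all contractions $S$ on }(H_n,\rho_n).
\end{equation}

\begin{proof}[Proof of Proposition \ref{block} for $p>2$]
Here $q=2$. Choose real orthonormal bases $\mathcal U_{n,j}$ of $H_n$ such that
\begin{equation}\label{flat}
|\langle u,u'\rangle|\le n2^{-n/2}\qquad(u\in\mathcal U_{n,j})
\end{equation}
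whenever $u'$ is a unit vector $e_\omega$, or $u'\in\mathcal U_{n,j'}$ with $j'\ne j$, or
$u'\in\iota_{j'}\mathcal U_{n-1,j'}$ with $j'\in J$. Independent Haar random bases almost surely have
this property for all large $n$. Indeed, there are at most $C4^n$ pairs, and each violates
\eqref{flat} with probability at most $2e^{-n^2/2}$.

Split the coordinates of $H_{n-1}$ into blocks of size $d_r$. Let $\|z\|_{[r]}$ be the $\ell^p$-sum
of the Euclidean norms of $z$ on these blocks. Put
\[
N_{n,j}(z)=n^{10}\Big(\sum_{u\in\mathcal U_{n,j}}|\langle z,u\rangle|^p\Big)^{1/p},\qquad
\rho_n(y)=\|y\|_2+\sum_{r=1}^6K^{7-r}\|P_ry\|_{[r]} .
\]
We use repeatedly the inequality $\|c\|_p\le\|c\|_\infty^{1-2/p}\|c\|_2^{2/p}$. It shows that
\begin{equation}\label{small}
N_{n,j}(z)\le1\quad\text{if }\|z\|_2\le4\text{ and }
\max_{u\in\mathcal U_{n,j}}|\langle z,u\rangle|\le 2^{-\sqrt n/3}.
\end{equation}
It also shows that $\rho_n(y)\le2$ if $\|y\|_2\le1$ and $\|y\|_\infty\le2n2^{-n/2}$, since then
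each block of $P_ry$ has norm at most $4n2^{-n/4}$. Part (a) is now clear.

\smallskip

(b) Let $u$ be uniformly distributed on $\mathcal U_{n,j}$, and let $\alpha=1$. The term $N_{n,j}$ of
$\nu_n(w)$ vanishes. The remaining terms of $\nu_{n-1}(w),\nu_n(w),\nu_{n+1}(w)$ are bounded by
\eqref{flat} and the two observations just made.

\smallskip

(c) Let $\Lambda_n=\{(j,u):u\in\mathcal U_{n,j}\}$. For $i=(j,u)$ put
$f_i(x_n)=\varphi_i(x)=\langle x_n,u\rangle$ and $v_i=\iota_ju$. Level $n+1$ of $\Phi^n_Ix$ is
$z=\sum_j\iota_jz_j$, where $z_j$ is the orthogonal projection of $x_n$ onto the span of
$\{u:(j,u)\in I\}$. Thus $\|z\|_2\le4$.

By \eqref{flat} and the Cauchy--Schwarz inequality, the coefficients of $z_j$ in
$\mathcal U_{n,j'}$ for $j'\ne j$ are at most $(n+1)\theta_n^{1/2}$. The same bound holds for the
coefficients of $\iota_jz_j$ in each $\mathcal U_{n+1,j'}$. For $j=(h,\eta)$ we have
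\[
x_n-\pi_jz=(x_n-z_j)+z_{(h,-\eta)},
\]
and the coefficients of $x_n-z_j$ in $\mathcal U_{n,j}$ are at most $\theta_n$ by assumption. So
\eqref{small} bounds all the terms $N_{n,j}(x_n-\pi_jz)$ and $N_{n+1,j}(z)$. Since
$n+1\notin\mathcal R$, this proves (c).

\smallskip

(d) The domain of $S$ is a Hilbert space. Each coordinate of $y\in H_n$ is at most $\rho_n(y)/K$ in
modulus, so $\|S\|_{HS}\le2^{n/2}/K$. Hence $\sum_i\|f_i\circ S\|\le4\cdot2^n/K$.

\smallskip

(e) Put $U=P_rSQ_r$. Its Euclidean operator norm is at most $CK^6$. Choose a block of size $d_r$
uniformly at random, and let $\zeta$ be $d_r^{-1/2}$ times a vector of independent random signs on
this block. Put $z=U^*\zeta$, so that $h^2:=\Ex\|z\|_2^2=2^{1-n}\|U\|_{HS}^2$. Since $P_rQ_r=0$,
\begin{equation}\label{test}
\|z\|_2^2=\langle Uz,\zeta\rangle\le\|Uz\|_{[r]}\le K^{r-7}\rho_n(Q_rz)
\le\frac CK\|z\|_2+K^5\sum_{t<r}\|P_tQ_rU^*\zeta\|_{[t]} .
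\end{equation}
Fix $t<r$ and put $V=P_tQ_rU^*$. Let $\Pi$ run through the projections onto the blocks of size
$d_t$. Conditionally on the block of $\zeta$, the numbers $\Ex\|\Pi V\zeta\|_2^2$ are at most
$\|V\|^2d_t/d_r$, and their sum is at most $\|V\|^2$. The Kahane--Khintchine inequality gives
\[
\Ex\|V\zeta\|_{[t]}\le C\|V\|(d_t/d_r)^{1/2-1/p}\le K^{-6}.
\]
So \eqref{test} yields $h^2\le C(h+1)/K$. Hence $h^2\le C/K$, which is \eqref{HS}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{block} for $p<2$]
Put $\gamma_n=1/\log n$. We may assume that $\gamma_n\le1/q-1/2$ and $p_n\ge p_{n_0}>p$. For an
integer $s\ge1$ let $\xi_\omega$ be independent random variables that take each of the values $\pm1$
with probability $1/(2s)$ and vanish otherwise. On $H_n$ and $H_{n-1}$ define
\[
\tau_{n,s}(z)=s^{1/q}\Big\|\sum_\omega z_\omega\xi_\omega\Big\|_{L^{p_n}} .
\]
Coordinate projections are contractive for this norm. By independence and symmetry,
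\begin{equation}\label{upper}
\tau_{n,s}(z)\le s^{1/q-1/t}\|z\|_t\qquad(p_n\le t\le2).
\end{equation}
Suppose that $z$ has at most $d$ non-zero coordinates. The cases $t=p_n$ and $t=2$ give
\begin{equation}\label{window}
\tau_{n,s}(z)\le(d/s)^{\gamma_n}\|z\|_q,\qquad
\tau_{n,s}(z)\le\min(d/s,s/d)^{\gamma_n}d^{1/q}\|z\|_\infty .
\end{equation}
In the other direction, if $u$ has exactly $s$ non-zero coordinates, all of modulus one, then
\begin{equation}\label{lower}
|\langle z,u\rangle|=s\,\Big|\Ex\Big(\sum z_\omega\xi_\omega\Big)\Big(\sum u_\omega\xi_\omega\Big)\Big|
\le Cs^{1/q'}\tau_{n,s}(z).
\end{equation}
This is H\"older's inequality, because $|\sum u_\omega\xi_\omega|$ is dominated by a binomial
variable of mean $1$, whose moments are bounded independently of $s$.

Number the elements of $J$ by $1,\dots,4$, and let $R_n=2^{\lceil10\log^2n\rceil}$, so that
$R_n^{\gamma_n}\ge n^{10}$. Put $s_{n,j}=R_n^j$ for even $n$ and $s_{n,j}=2^nR_n^{-j}$ for odd $n$.
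Define
\[
N_{n,j}=n^{10}\tau_{n,s_{n,j}},\qquad \rho_n(y)=\|y\|_q+K\sum_{r=1}^6\tau_{n,d_r}(P_ry).
\]
The scales are well separated. The numbers $1,s_{n,1},\dots,s_{n,4}$ differ from each other by
factors of at least $R_n$. The numbers $1,d_1,\dots,d_6$ differ by factors of at least
$2\cdot2^{n/13}$. Each $s_{n,j}$ differs by a factor of at least $2^{n/13}$ from each $s_{n\pm1,j'}$,
and from the scales $d_r$ of the levels $n$ and $n+1$. Finally, $2^{-\gamma_nn/13}$ tends to zero
faster than any power of $1/K$. Part (a) follows from \eqref{upper} and \eqref{window}.

\smallskip

(b) Put $s=s_{n,j}$ and $\alpha=s^{1/q-1/2}$. Let $u$ be $s^{-1/2}$ times a vector of independent
random signs on a uniformly random set of $s$ coordinates. Then $\Ex\langle Su,u\rangle=\tr S$, and
\eqref{lower} gives the estimate for $\langle z,u\rangle$. The term $N_{n,j}$ of $\nu_n(w)$
vanishes. Every other term of $\nu_{n-1}(w),\nu_n(w),\nu_{n+1}(w)$ is evaluated at a vector with at
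most $s$ non-zero coordinates, each of modulus at most $2s^{-1/2}$. By \eqref{window} and the
separation of the scales, each such term is at most $C\alpha$.

\smallskip

(c) Let $\Lambda_n=\{0,1\}^n\times\{0,1\}$ be the index set of $H_{n+1}$. For $i=(\omega,h)$ put
$f_i(x_n)=x_n(\omega)$, $\varphi_i(x)=x_{n+1}(i)$ and $v_i=e_i$. Level $n+1$ of $\Phi_I^nx$ is the
restriction $z$ of $x_{n+1}$ to $I$. Thus $\|z\|_q\le1$. Since $n+1$ is odd, \eqref{window} gives
\[
N_{n+1,j}(z)\le(n+1)^{10}(\theta_nR_{n+1}^4)^{\gamma_{n+1}}\le1 .
\]
For $j=(h,\eta)$ let $\Pi$ be the coordinate projection onto $\{\omega:(\omega,h)\in I\}$. Then
\[
x_n-\pi_jz=\Pi(x_n-\pi_jx_{n+1})+(x_n-\Pi x_n).
\]
The first term has $N_{n,j}$-norm at most $1$. The second has $\ell^q$-norm at most $1$ and
supremum norm at most $\theta_n$. Since $n$ is even, \eqref{upper} with $t=2$ bounds its
$N_{n,j}$-norm by $n^{10}R_n^2\theta_n^{1-q/2}\le1$. This proves (c).

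\smallskip

(d) Let $r\in\{1,2\}$ and $s=d_r$. Take any $s$ of the coordinate functionals $\psi_\omega$ of
$P_rS$. By \eqref{lower} we have $\|\sum\pm\psi_\omega\|\le Cs^{1/q'}/K$ for all choices of signs.
The domain of $S$ has type $t$ with constant $1$, so by duality
\[
\Big(\sum\|\psi_\omega\|^{t'}\Big)^{1/t'}\le\max_\pm\Big\|\sum\pm\psi_\omega\Big\|.
\]
Since $1/t-1/q\le n^{-1/2}$, H\"older's inequality gives
$\sum\|\psi_\omega\|\le Cs\,2^{\sqrt n}/K$. Now partition the coordinates into sets of size $s$, and
add up over these sets and over $r=1,2$. We get $\sum_i\|f_i\circ S\|\le C2^{n+\sqrt n}/K$.

\smallskip

(e) Put $U=P_rSQ_r$ and $s=d_r$. By \eqref{window} we have $\rho_n(Q_re_\omega)\le C$, so the columns
of $U$ have $\ell^q$-norm at most $C$. The norm of $U$ on $\ell^q$ is at most $CK$, so its rows have
$\ell^{q'}$-norm at most $CK$.

Consider $s$ entries of $U$ that lie in distinct rows and distinct columns, and let $\Sigma$ be the
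sum of their moduli. Let $u$ carry independent random signs on these columns. Let $u'$ carry the
same signs on the corresponding rows, multiplied by unimodular scalars so that
$\Ex\langle Uu,u'\rangle=\Sigma$. We have $\rho_n(Q_ru)\le Cs^{1/q}$, by $P_rQ_r=0$, \eqref{window}
and the separation of the $d_t$. Hence \eqref{lower} gives
\[
\Sigma\le Cs^{1/q'}K^{-1}\max\rho_n(Q_ru)\le C_1s/K
\]
for some constant $C_1\geq1$.

Call an entry \emph{large} if its modulus exceeds $C_1/K$. A maximal family of large entries in
distinct rows and columns has fewer than $s$ members. So all large entries lie in the union of $s$
rows and $s$ columns. A row contains at most $(CK^2)^{q'}$ large entries, each of modulus at most
$C$, and a column has Euclidean norm at most $C$. Thus the large entries contribute at most
$C2^{n/2}K^{2q'}$ to $\|U\|_{HS}^2$. The other entries contribute at most $C2^nK^{q-2}$, by the
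$\ell^q$-bound on the columns. This proves \eqref{HS}.
\end{proof}

\section{Concluding examples and problems}\label{final}

The case $\mathfrak N=\{0\}$ of Theorem \ref{realise} solves \cite[Problem 1.e.9]{LT}.

\begin{ex}
There is a closed subspace $X\subset E$ that fails the A.P., and even the C.A.P., although
$\K(X)=\A(X)$. For $E=\ell^p$ with $1<p<\infty$ the space $X$ is uniformly convex.
\end{ex}

In the next example the case $r=0$ answers \cite[Question 4.9]{TW22} in the negative for every
$p\ne2$. The cases $r\ge1$ extend \cite[Example 3.12]{TW22} from $p>4$ to all $p\neq2$.

\begin{ex}
For every integer $r\ge0$ there is a closed subspace $X\subset E$ such that $\dim\QA_X=r+1$ and
exactly $r$ closed ideals of $\K(X)$ lie strictly between $\A(X)$ and $\K(X)$. These ideals form a
chain.
\end{ex}

\begin{proof}
Apply Theorem \ref{realise} to $\mathfrak N=t\,\mathbb K[t]/(t^{r+2})$. Its non-trivial ideals are
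$(t^2),\dots,(t^{r+1})$.
\end{proof}

Finally we pass to an infinite direct sum of the kind used in \cite[Example 4.5]{TW22}. We regard
$E^*$ as a Banach algebra with the zero product, so that all its closed subspaces are ideals.

\begin{ex}
There are a closed subspace $Z\subset E$ and a bounded surjective homomorphism $\QA_Z\to E^*$, which
is an isomorphism if $E\ne\ell^1$. The algebra $\QA_Z$ has exactly $\mathfrak c$ closed ideals if
$E\ne\ell^1$, and exactly $2^{\mathfrak c}$ if $E=\ell^1$. No subspace of $E$ gives more.
\end{ex}

\begin{proof}
Apply Theorem \ref{matrix} with $W_k=\operatorname{diag}(1,1/k)$. Then $X=Y_0\oplus Y_1$, and
$\mathfrak B$ is spanned by the formal identity $V:Y_0\to Y_1$. Thus all compact operators
$Y_0\to Y_0$, $Y_1\to Y_1$ and $Y_1\to Y_0$ are approximable. There is also a bounded functional
$b$ on $\K(Y_0,Y_1)$ with $b(V)=1$ whose kernel is $\A(Y_0,Y_1)$.

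Let $Z=(\oplus_{\mathbb N}Y_0)_E\oplus Y_1$, which embeds into $E$. For $T\in\K(Z)$ let $T_i$ be the
component of $T$ from the $i$th copy of $Y_0$ to $Y_1$, and put $\chi(T)=(b(T_i))_i$. For finitely
supported $c$ we have $\|\sum c_iT_i\|\le C\|c\|_E\|T\|$. So $\chi:\K(Z)\to E^*$ is bounded, and it
vanishes on $\A(Z)$. It is onto, since each $a\in E^*$ is the image of the compact operator
$((y_i),y)\mapsto(0,V\sum a_iy_i)$.

A compact operator $Y_0\to Z$ is the norm limit of its truncations to finitely many summands. Modulo
an approximable operator it therefore takes its values in $Y_1$. Since $\K(Y_1)=\A(Y_1)$, we get
$\chi(ST)=0$ for $S,T\in\K(Z)$, so $\chi$ is a homomorphism. If $E\ne\ell^1$, then each
$T\in\K(Z)$ is the norm limit of its finite corners, and hence $\ker\chi=\A(Z)$.

The space $E^*$ has at least $\mathfrak c$ closed subspaces. The space $\ell^\infty$ has at least
$2^{\mathfrak c}$, namely the kernels of the ultrafilter limits. For the upper bounds let
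$X\subset E$ be any closed subspace. Then $\K(X)$ has cardinality at most $\mathfrak c$. If
$E\neq\ell^1$, then $X^*$ is separable, and so is $\K(X)\subset\K(X,E)=\A(X,E)$.
\end{proof}

Our results do not characterise the infinite-dimensional algebras $\QA_X$. The matrix size is fixed
in Theorem \ref{matrix}, and the constants in its proof depend on it.

\begin{qu}
Which infinite-dimensional radical Banach algebras are isomorphic to some $\QA_X$? In particular,
does every closed radical subalgebra of $\K(\ell^2)$ occur?
\end{qu}

\end{document}
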